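\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\begin{document}
\title{A proof of eventual irreducibility for Jacobi polynomials with rational parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the irreducibility theorem for Legendre polynomials, in all sufficiently large degrees, to the Jacobi polynomials $P_n^{(\alpha,\beta)}$ with arbitrary rational parameters. Suppose that neither parameter is a negative integer and that $(\alpha,\beta)$ is not one of the four Chebyshev pairs. Then, for large $n$, the polynomial is irreducible over $\Q$ apart from at most one explicit linear factor. This factor occurs only for $\alpha=\beta$ and for the pairs $(\pm\frac32,\frac52)$ and $(\frac52,\pm\frac32)$. If the parameters are not both half-integers, an energy inequality confines the roots of small factors to a finite set, and congruences in the degree show that a root which recurs infinitely often is the cosine of a rational multiple of $\pi$. For half-integers we compare two bounds for the discriminant of a factor. As consequences we answer a question of Nguyen-Dang and prove a conjecture of Gutkin and Lagarias in all large degrees.
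\end{abstract}

\noindent\textbf{Keywords:} Jacobi polynomials; irreducibility; heights; discriminants; Newton polygons.

\noindent\textbf{Mathematics Subject Classification (2020):} Primary 11R09; Secondary 11G50, 33C45.

\section{Introduction}

The Jacobi polynomials are given by
\begin{equation}\label{def}
P_n^{(\alpha,\beta)}(x)=\sum_{j=0}^n\binom{n+\alpha}{n-j}\binom{n+\beta}{j}\Bigl(\frac{x-1}2\Bigr)^j\Bigl(\frac{x+1}2\Bigr)^{n-j}.
\end{equation}
For $\alpha=\beta=0$ they are the Legendre polynomials. Deng \cite{Deng} proved Stieltjes' conjecture that these are irreducible, apart from the factor $x$ in odd degree. We settle the same question in large degree for every rational pair. Put
\[
E_n(x)=\begin{cases}
x,&\alpha=\beta,\ n\text{ odd},\\
2x-1,&(\alpha,\beta)=(\pm\frac32,\frac52),\ n\equiv2\pmod3,\\
2x+1,&(\alpha,\beta)=(\frac52,\pm\frac32),\ n\equiv2\pmod3,\\
1,&\text{otherwise}.
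\end{cases}
\]

\begin{theorem}[Eventual irreducibility]\label{main}
Let $\alpha,\beta\in\Q\setminus\{-1,-2,\ldots\}$, not both in $\{\frac12,-\frac12\}$. There is an $n_0(\alpha,\beta)$ such that, for $n\ge n_0(\alpha,\beta)$, the quotient $P_n^{(\alpha,\beta)}/E_n$ is an irreducible polynomial in $\Q[x]$.
\end{theorem}

This accounts for all rational pairs. The pairs $(\pm\frac12,\pm\frac12)$ give the Chebyshev polynomials of the four kinds, whose factorization is read off from the cyclotomic polynomials. For a positive integer $l$, the polynomial $P_n^{(-l,\beta)}$ is a constant multiple of $(x-1)^lP_{n-l}^{(l,\beta)}$ \cite[(4.22.2)]{Szego}, and similarly in $\beta$. The threshold must depend on the parameters, because of a known family of Krawtchouk zeros: $P_{2j}^{(2j+2,2j-1)}(0)$ is a multiple of $\binom{4j-1}j-3\binom{4j-1}{j-1}=0$. We do not compute $n_0$, so the small Legendre degrees covered by \cite{Deng} are not reproved here.

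The closest earlier work is that of Nguyen-Dang \cite{ND}, who developed Deng's resultant method. He proves eventual irreducibility for integral pairs, with uniformity in the parameter when $\alpha=\beta$, and irreducibility in every degree for $(1,1)$ and $(\pm\frac13,\pm\frac12)$. He also determines the Galois groups of the Legendre polynomials and of several other families. Under the hypothesis of the next corollary, \cite[Theorem~1.6]{ND} gives, for large $n$, an irreducible factor of degree $n-o(n)$ with full symmetric Galois group, and leaves open whether the cofactor is constant. Theorem~\ref{main} shows that it is.

\begin{corollary}\label{galois}
Let $\alpha,\beta\in\Q\setminus\{-1,-2,\ldots\}$. If the denominator of $\alpha+\beta$ is even and at least as large as those of $\alpha$ and $\beta$, then $P_n^{(\alpha,\beta)}$ has Galois group $S_n$ for all large $n$.
\end{corollary}

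The pairs $(\frac32,\pm\frac12)$ give all large cases of a conjecture of Gutkin and Lagarias from 1991. Borisov, Filaseta, Lam and Trifonov \cite{BFLT} proved it for almost all $M$.

\begin{corollary}\label{gutkin}
For all large $M$, the polynomial $(M-1)(z^{M+1}-1)-(M+1)(z^M-z)$ is an irreducible polynomial times $(z-1)^3$ if $M$ is even, and times $(z-1)^3(z+1)$ if $M$ is odd.
\end{corollary}

From \cite{Deng} we take the comparison of real and $p$-adic root differences, the projective distance, the Chebyshev--Hadamard estimate and the reduction of the differential equation modulo $p$. Long Newton edges are used as in \cite{Wahab,ND}. We also borrow Dwork's transfer argument \cite{DGS}, the positivity of $p$-adic energy \cite{FRL}, and extrapolation from congruences in the manner of Perelli and Zannier \cite{PZ}. Section~5 builds on the use of discriminants and of roots $p$-adically close to roots of unity in \cite{Borisov,BFLT}. For Legendre polynomials, Kadets and Mangoubi \cite{KM} treated the problem of Section~4 by $2$-adic interpolation.

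\subsection{Preliminary theorems}

Throughout, $\alpha,\beta$ are as in Theorem~\ref{main}, $d$ is their least common denominator, and
\[
y_n(t)=P_n^{(\alpha,\beta)}(1-2t),\qquad M=2n+\alpha+\beta+1.
\]
A half-integer is an element of $\frac12+\Z$. The degree $n$ is sufficiently large, and $o(\cdot)$ refers to $n\to\infty$. Constants depend only on $\alpha,\beta$ unless stated otherwise.

\begin{theorem}[Basic properties {\cite[Chapters III and IV]{Szego}}]
We have $P_n^{(\alpha,\beta)}(-x)=(-1)^nP_n^{(\beta,\alpha)}(x)$ and
\begin{gather}
y_n(t)=\binom{n+\alpha}n\sum_{j=0}^n\binom nj\frac{(n+\alpha+\beta+1)_j}{(\alpha+1)_j}(-t)^j,\label{hyp}\\
y_n''+\Bigl(\frac{\alpha+1}t-\frac{\beta+1}{1-t}\Bigr)y_n'+\frac{n(n+\alpha+\beta+1)}{t(1-t)}y_n=0,\label{ode}\\
y_n'(t)=-(n+\alpha+\beta+1)P_{n-1}^{(\alpha+1,\beta+1)}(1-2t).\label{der}
\end{gather}
The leading coefficient of $y_n$ is $\pm\binom{2n+\alpha+\beta}n$, and its roots are simple and different from $0,1$. The function $u=(\sin\varphi)^{\alpha+1/2}(\cos\varphi)^{\beta+1/2}y_n(\sin^2\varphi)$ satisfies
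\begin{equation}\label{normal}
u''+\Bigl(M^2-\frac{\alpha^2-1/4}{\sin^2\varphi}-\frac{\beta^2-1/4}{\cos^2\varphi}\Bigr)u=0.
\end{equation}
For parameters greater than $-1$, in every degree, the roots of a Jacobi polynomial lie in $(-1,1)$, and consecutive polynomials have no common root.
\end{theorem}

\begin{theorem}[Darboux {\cite[Theorem 8.21.7]{Szego}}]\label{darboux}
For fixed $\epsilon>0$ and large $n$, we have $|P_n^{(\alpha,\beta)}(\cos\theta)|\asymp_\epsilon n^{-1/2}\ee^{n\im\theta}$ uniformly for $\im\theta\ge\epsilon$.
\end{theorem}

\begin{theorem}[Hahn {\cite{Hahn}, \cite[(18.15.1)]{DLMF}}]\label{hahn}
Fix $0<\varphi<\pi/2$, put $\psi_n=M\varphi-\alpha\pi/2-\pi/4$, and define formal series
\[
F_\gamma(w)=\sum_{l\ge0}\frac{(\frac12+\gamma)_l(\frac12-\gamma)_l}{l!}w^l,\qquad
\sum_{m\ge0}s_mw^m=F_\alpha\Bigl(\frac{1-\ii\cot\varphi}2w\Bigr)F_\beta\Bigl(\frac{1+\ii\tan\varphi}2w\Bigr).
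\]
With $u$ as in \eqref{normal}, for every fixed $L$,
\[
u(\varphi)=\frac{2^M\mathrm B(n+\alpha+1,n+\beta+1)}\pi\Bigl(\sum_{m<L}\frac{\re(\ee^{\ii\psi_n}s_m)}{(M+1)_m}+O_{\varphi,L}(n^{-L})\Bigr).
\]
The prefactor is asymptotic to $(\pi n)^{-1/2}$.
\end{theorem}

This is usually stated for $\alpha,\beta>-1$, and the general case follows. Indeed, the relation
\[
MP_n^{(\alpha,\beta)}=(n+\alpha+\beta+1)P_n^{(\alpha,\beta+1)}+(n+\alpha)P_{n-1}^{(\alpha,\beta+1)}
\]
and its mirror image give, for all real parameters, an expansion $n^{-1/2}\re(\ee^{2\ii n\varphi}\sum c_mn^{-m})$. The $c_m$ are uniquely determined and real analytic in $(\alpha,\beta)$, so they agree with Hahn's everywhere.

\begin{theorem}[Newton polygons]\label{newton}
Over an unramified extension of $\Q_p$, an edge of a Newton polygon with horizontal length $q$ and vertical change $\mp1$ corresponds to an irreducible factor of degree $q$, whose roots have valuation $\pm1/q$.
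\end{theorem}

We write $h$ for the absolute logarithmic height on $\overline\Q$ and on $\mathbb P^1(\overline\Q)$; see \cite{BG}.

\begin{theorem}[Mahler \cite{Mahler}, Dobrowolski \cite{Dob}]\label{heights}
Let $z\ne0$ have primitive minimal polynomial $g\in\Z[Z]$ of degree $\ell$. Then $\ell^{-1}\log|\disc g|\le\log\ell+2\ell h(z)$. If $z$ is not a root of unity, then $\ell h(z)\gg(\log2\ell)^{-3}$.
\end{theorem}

We also use Northcott's theorem, Siegel's lemma, the prime number theorem in progressions, and the bounds $\log\tau(N)=o(\log N)$ and $\omega(N)\le(1+o(1))\log N/\log\log N$ for the numbers of divisors and of prime divisors of $N$.

\subsection{Outline of the proof}

A reducible polynomial of degree at most $n$ has a root of degree at most $n/2$. We show that such a root of $P_n^{(\alpha,\beta)}$ is a root of $E_n$.

Section~2 determines the $p$-adic size of the pair $(y_n',y_n)$ up to a power of $n$, at every point and every prime. In particular, the roots have bounded height. Sections~3 and~4 concern parameters that are not both half-integers. Section~3 bounds the degree of a small factor, so that only finitely many roots $\xi$ remain. If one of them occurs for infinitely many $n$, Section~4 shows that $y_n(\xi)/y_n'(\xi)$ has height $o(n)$ along \emph{all} $n$. Congruences then make this ratio an algebraic function of $n$, which forces $1-2\xi\in\cos(\pi\Q)$. Section~5 reaches the same conclusion for half-integers, using wild ramification at the primes dividing $M$ and nearby integers. Section~6 determines the possible cosines.

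\section{Local estimates and the height of a root}

In this section we estimate $y_n$ and $y_n'$ at every place and apply the product formula. Fix embeddings of $\overline\Q$ in $\mathbb C$ and in each $\overline\Q_p$, with $v_p(p)=1$ and $|p|_p=1/p$. We write $\langle f(\xi)\rangle$ for the mean of $f$ over the conjugates of $\xi$ over $\Q$.

\subsection{The complex place}

\begin{lemma}\label{complex}
On $[0,1]$ we have $|y_n|+|y_n'|\le\ee^{o(n)}$. Uniformly for the complex roots $\xi=\sin^2(\theta_0/2)$ of $y_n$, we have $\im\theta_0=o(1)$ and $\log|y_n'(\xi)|=o(n)$.
\end{lemma}

\begin{proof}
Theorem~\ref{darboux} gives $\im\theta_0=o(1)$. With the maximum principle and Cauchy's estimate it also gives the upper bounds.

For the lower bound take $\im\theta_0\ge0$. Consecutive terms in \eqref{hyp} have ratio $O(n^2|t|)$, so $|\xi|\gg n^{-2}$. By symmetry $|1-\xi|\gg n^{-2}$, and hence $|\sin\theta_0|\gg1/n$. The function $Y(\theta)=P_n^{(\alpha,\beta)}(\cos\theta)$ satisfies
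\[
Y''+\frac{\alpha-\beta+(\alpha+\beta+1)\cos\theta}{\sin\theta}Y'+n(n+\alpha+\beta+1)Y=0.
\]
Fix $0<\epsilon<1$ and move vertically from $\theta_0$ to the point $\theta_1$ with $\im\theta_1=\epsilon$. Along this segment $|\sin\theta|$ increases, so $(Y,Y'/n)$ solves a linear system with coefficients $O(n)$. Theorem~\ref{darboux} and Gronwall's inequality give $1\le|Y(\theta_1)|\le\ee^{C\epsilon n}|y_n'(\xi)|$ for large $n$, with $C$ independent of $\epsilon$.
\end{proof}

\subsection{The finite places}

For algebraic $t\ne0,1$ put
\[
G=(1+(1-t)X)^\alpha(1-tX)^\beta,\quad S=(1+(1-t)X)(1-tX),\quad K=GS^n=\sum_{j\ge0}\kappa_jX^j.
\]
By \eqref{def} and \eqref{der},
\begin{equation}\label{V}
V_n(t):=(\kappa_{n-1},\kappa_n)=\Bigl(\frac{-y_n'(t)}{n+\alpha+\beta+1},\ y_n(t)\Bigr).
\end{equation}
Let $L=SK'/K$, a polynomial of degree at most one with $L(0)=(n+\alpha)(1-t)-(n+\beta)t$, and let $T=\sum_{j\le n-2}\kappa_jX^j$. The polynomial $LT-ST'=S(K-T)'-L(K-T)$ has degree at most $n-1$. Therefore
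\begin{equation}\label{trunc}
LT-ST'=(n-1)\kappa_{n-1}X^{n-2}+\bigl(n\kappa_n+((n-1)(1-2t)-L(0))\kappa_{n-1}\bigr)X^{n-1}.
\end{equation}

For a prime $p$, the least absolute value of a root of $S$ is $r_0=1/\max(1,|t|_p)$. Let $r=r_p(t)$ be the minimum of $r_0$ and the $p$-adic radius of convergence of $G$. It does not depend on $n$. The binomial series shows that $r=r_0$ for $p\nmid d$, and that $r\ge r_0|d|_p/p$ in general. Define
\[
\Delta_p(n,t)=-\log\max\bigl(|\kappa_{n-1}|_pr^{n-1},\,|\kappa_n|_pr^n\bigr).
\]

\begin{theorem}[Local bound]\label{local}
Put $\lambda_p=\lfloor\log_p(3dn)\rfloor\log p$ for $p\nmid d$, and $\lambda_p=\log(Cn)$ for $p\mid d$, with a suitable constant $C$. Then $0\le\Delta_p(n,t)\le\lambda_p$ for all $p$ and $t$.
\end{theorem}

\begin{proof}
Let $|\cdot|_\rho$ be the multiplicative Gauss norm of radius $\rho$, on convergent series and on rational functions. For $\rho<r$ we have $|K|_\rho^d=|K^d|_\rho=1$. Thus $|\kappa_j|_pr^j\le1$, and $\Delta_p\ge0$.

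Put $\eta=K'/K-T'/T=(LT-ST')/(ST)$. Since $|ST|_\rho\ge1$, formula \eqref{trunc} gives
\begin{equation}\label{eta}
\rho|\eta|_\rho\le|d|_p^{-1}(\rho/r)^n\ee^{-\Delta_p}\qquad(\rho\ge r).
\end{equation}

Suppose first that $r_0\le(1+1/n)r$; this includes every $p\nmid d$. Take $\rho$ slightly larger than $r_0$. The coefficient of $X^{-1}$ in the Laurent expansion of $\eta$ at radius $\rho$ has absolute value at most $\rho|\eta|_\rho$. It is the sum of the residues in $|X|_p\le r_0$, and so equals
\[
n+\alpha-m,\qquad n+\beta-m\qquad\text{or}\qquad2n+\alpha+\beta-m,
\]
where $m\le n-2$ counts the roots of $T$ in that disc. This number is $N/d$ for an integer $N$ with $0<|N|\le3dn$. Letting $\rho$ decrease to $r_0$ in \eqref{eta} gives $\ee^{-\Delta_p}\ge|N|_p(r/r_0)^n$, as required.

Otherwise $p\mid d$, the radius of convergence of $K$ is exactly $r$, and $\rho=(1+1/n)r$ is less than $r_0$. The rational functions $g_j=K^{(j)}/(j!K)$ have no pole in $|X|_p\le\rho$, so $|\kappa_j|_p=|g_j(0)|_p\le|g_j|_\rho$. Taylor's formula gives the formal identity
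\[
\sum_{j\ge0}g_j(X)Y^j=\frac{T(X+Y)}{T(X)}\exp\Bigl(\sum_{i\ge1}\frac{\eta^{(i-1)}(X)}{(i-1)!}\frac{Y^i}i\Bigr).
\]
Give $X$ the radius $\rho$ and $Y$ the radius $\rho'=(1+\frac1{2n})r$. Every rational function $f$ satisfies $|f^{(i)}/i!|_\rho\le|f|_\rho\rho^{-i}$. Hence the first factor has norm at most $1$, and the exponent has norm at most
\[
\rho|\eta|_\rho\sup_ii(\rho'/\rho)^i\le(2n+2)\rho|\eta|_\rho.
\]
If this were less than $1/p$, the exponential would have norm at most $1$. Then $|\kappa_j|_p\le\rho'^{-j}$ for all $j$, which is impossible since $\rho'>r$. Thus $\rho|\eta|_\rho\gg1/n$, and \eqref{eta} completes the proof.
\end{proof}

\subsection{The product formula}

By Chebyshev's estimate,
\begin{equation}\label{lambda}
\sum_{p\le x}\lambda_p\ll x+\sqrt n\log n,\qquad\lambda_p=0\quad(p>3dn).
\end{equation}
Put $H(\xi)=-\sum_p\langle\log r_p(\xi)\rangle$ and $\Delta(n,\xi)=\sum_p\langle\Delta_p(n,\xi)\rangle$. Since $r_p\le1$, the height of $V_n(\xi)$ as a point of $\mathbb P^1$ satisfies
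\begin{equation}\label{hV}
h(V_n(\xi))\le nH(\xi)-\Delta(n,\xi)+\bigl\langle\log\|V_n(\xi)\|_\infty\bigr\rangle,
\end{equation}
where $\|\cdot\|_\infty$ is the complex maximum norm.

\begin{lemma}\label{bounded}
Uniformly for the roots $\xi$ of $y_n$, we have $H(\xi)=\Delta(n,\xi)/n+o(1)$ and $h(\xi)=O(1)$.
\end{lemma}

\begin{proof}
At a root, $\log|\kappa_{n-1}|_p=-(n-1)\log r_p-\Delta_p$. The product formula and Lemma~\ref{complex} give $(n-1)H(\xi)=\Delta(n,\xi)+o(n)$, and $\Delta(n,\xi)=O(n)$ by \eqref{lambda}. Finally, $h(\xi)\le H(\xi)+O(1)$, because $r\le r_0$ and the complex roots are bounded.
\end{proof}

\section{An upper bound for the degree of a small factor}

In this section and the next, $\alpha$ and $\beta$ are not both half-integers.

\begin{theorem}[Bounded degree]\label{degree}
There is a finite set, independent of $n$, containing every root of $y_n$ of degree at most $n/2$.
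\end{theorem}

Let $\cZ$ be the set of roots of $y_n$. Following \cite{Deng}, put
\[
\delta_p(\xi,\eta)=-\log|\xi-\eta|_p+\log^+|\xi|_p+\log^+|\eta|_p\ge0,\qquad
D_p(\xi)=\sum_{\eta\in\cZ\setminus\{\xi\}}\delta_p(\xi,\eta).
\]
For $\xi\in\cZ$, multiplicativity of the Gauss norm $\|\cdot\|_p$ gives
$D_p(\xi)=\log\|y_n\|_p-\log|y_n'(\xi)|_p+(n-2)\log^+|\xi|_p$.
If $p\nmid d$, then $\|y_n\|_p\le1$ by \eqref{def}, so \eqref{V} and Theorem~\ref{local} give
\begin{equation}\label{row}
D_p(\xi)\le\Delta_p(n,\xi)-\log|n+\alpha+\beta+1|_p\le2\lambda_p\qquad(p\nmid d).
\end{equation}
We show that these sums are large on average over $\cZ$, but small on average over a small factor of large degree.

\begin{lemma}\label{edge}
The polynomial $y_n$ has an irreducible factor over $\Q$ of degree $n-o(n)$, and $\sum_{p\nmid d}\sum_{\xi\in\cZ}D_p(\xi)\ge c_0n^2$ for a constant $c_0>0$.
\end{lemma}

\begin{proof}
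Fix $\theta<1$ close to $1$. We use primes $p\equiv\sigma\pmod d$, where $\sigma=\pm1$. Let $a,b\in(0,1]$ be congruent to $\sigma\alpha,\sigma\beta$ modulo $1$. For large $p$, the least positive integer $j$ with $v_p(\alpha+j)>0$ is $ap-\alpha$, and the valuation there is $1$. The same holds for $\beta$ and $bp-\beta$.

If $\alpha-\beta\notin\Z$, take $\sigma=1$ and assume by symmetry that $a<b$. Choose $p$ so that $q=ap-\alpha$ lies in $[\theta n,n]$. For $\theta>a/b$ we have $p>n$ and $bp-\beta>n$. The coefficient $\binom{n+\alpha}{n-j}\binom{n+\beta}j$ then has valuation $1$ for $j<q$ and $0$ for $j\ge q$. This gives an edge from $(0,1)$ to $(q,0)$ in the variable $t/(t-1)$.

If $\alpha-\beta\in\Z$, then $a=b\ne\frac12$, and we choose $\sigma$ so that $a>\frac12$. Choose $p$ so that the integer $q=M-(2a-1)p$ lies in $[\theta n,\frac{1+\theta}2n]$. Since $2a-1\le a\le1$, we have $p>n$ and $ap-\alpha>n$. The coefficient of $t^j$ in \eqref{hyp} has valuation $0$ for $j\le n-q$ and $1$ for $j>n-q$. This gives an edge from $(n-q,0)$ to $(n,1)$.

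In each case there are $\gg_\theta n/\log n$ such primes. By Theorem~\ref{newton}, each gives an irreducible factor over $\Q_p$ of degree $q\ge\theta n$, and any two of its roots have $\delta_p\ge(\log p)/q$. Thus $\sum_{\cZ}D_p\ge(q-1)\log p$. Summing over $p$ for one value of $\theta$ proves the second assertion, and letting $\theta\to1$ proves the first.
\end{proof}

\begin{lemma}[Separation]\label{sep}
For every $p$ and distinct $\xi,\eta\in\cZ$,
\[
|\xi-\eta|_p\ge s_\xi:=p^{-1/(p-1)}|d|_p\min(|\xi|_p,|1-\xi|_p).
\]
\end{lemma}

\begin{proof}
Take $\mu$ with $|\mu|_p=|d|_p\min(|\xi|_p,|1-\xi|_p)$, and put $w(Y)=y_n(\xi+\mu Y)$. By \eqref{ode}, $w''=fw'+gw$ for power series $f,g$ with integral coefficients. As $w(0)=0$, it follows that $|w^{(j)}(0)|_p\le|w'(0)|_p$. Since $v_p(j!)\le(j-1)/(p-1)$, the linear term of $w$ dominates for $0<|Y|_p<p^{-1/(p-1)}$.
\end{proof}

Let $\cA\subset\cZ$ be the set of conjugates of a root of degree $k\le n/2$. By Lemma~\ref{edge}, $k=o(n)$.

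\begin{lemma}\label{smallrows}
We have $\displaystyle\frac1{kn}\sum_{p\nmid d}\sum_{\xi\in\cA}D_p(\xi)\le O(k^{-1/2})+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{row} and \eqref{lambda}, the primes $p\le x=n/\sqrt k+k+1$ contribute at most the stated amount. For $p>x$ we have $D_p\ll\log p$, and we count the $\xi\in\cA$ with $D_p(\xi)>0$.

If $\xi$ or $1-\xi$ is not a unit, its valuation has absolute value at least $1/k$. On the other hand, Lemma~\ref{bounded} gives
\[
\sum_p\sum_{\xi\in\cA}\bigl(|v_p(\xi)|+|v_p(1-\xi)|\bigr)\log p=O(k).
\]
Such pairs $(p,\xi)$ therefore add $O(k^2)$ to the double sum in the lemma.

The other elements of $\cA$ have distinct reductions. Indeed, if $\zeta$ is an unramified lift of the reduction of $\xi$, then $v_p(\xi-\zeta)\ge1/k>1/(p-1)$, so two elements in one class would contradict Lemma~\ref{sep}. If $D_p(\xi)>0$, the reduction of $\xi$ is a root of multiplicity $m\ge2$ of the reduction of a primitive multiple of $y_n$. It is an ordinary point of \eqref{ode}, so $p\mid m(m-1)$ and $m\ge p$. There are thus at most $n/p\le\sqrt k$ such $\xi$, and none if $p>n$. They add $O(n\sqrt k)$.
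\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{degree}}]
Put $c_\xi=1/k-1/n$ on $\cA$ and $c_\xi=-1/n$ on $\cZ\setminus\cA$. Then $\sum c_\xi=0$ and $\sum c_\xi^2\le1/k$. For each place $v$ of $\Q$ define the energy
\[
\cE_v=-\sum_{\xi\ne\eta}c_\xi c_\eta\log|\xi-\eta|_v,
\]
where the sum is over ordered pairs in $\cZ$. The weights are Galois invariant, so $\sum_v\cE_v=0$.

At the complex place, Lemma~\ref{complex} and the formula for the leading coefficient give $\sum_{\eta\ne\xi}\log|\xi-\eta|=-n\log4+o(n)$ for every $\xi$. Write the elements of $\cA$ as $\xi_i=\sin^2(\theta_i/2)$. The determinant of $(\cos j\theta_i)$, with $0\le j<k$, is $\pm2^{(k-1)^2}\prod_{i<i'}(\xi_i-\xi_{i'})$. Hadamard's inequality yields
\[
\prod_{i\ne i'}|\xi_i-\xi_{i'}|\le k^k4^{-(k-1)^2}\exp\bigl(k^2\max|\im\theta_i|\bigr).
\]
Expanding the weights, we obtain $\cE_\infty\ge-\log(16k)/k-o(1)$.

Let $p\mid d$. For $\rho>0$, the relation $|\xi-\eta|_p\le\rho$ partitions $\cZ$ into classes $B$. For small $\epsilon>0$,
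\[
\cE_p-\sum c_\xi^2\log\epsilon=\int_\epsilon^\infty\sum_B\Bigl(\sum_{\xi\in B}c_\xi\Bigr)^2\frac{d\rho}\rho\ge\sum c_\xi^2\log\frac{s_\xi}\epsilon,
\]
because $\{\xi\}$ is a class when $\rho<s_\xi$. By Lemma~\ref{bounded}, the mean of $\log s_\xi$ over each Galois orbit is bounded below. Hence $\cE_p\ge-O(1/k)$.

For $p\nmid d$ we use
\[
\cE_p=\sum_{\xi\ne\eta}c_\xi c_\eta\delta_p(\xi,\eta)+2\sum c_\xi^2\log^+|\xi|_p
\ge\frac1{n^2}\sum_{\xi\in\cZ}D_p(\xi)-\frac2{kn}\sum_{\xi\in\cA}D_p(\xi).
\]
Adding over all places and applying Lemmas~\ref{edge} and~\ref{smallrows} gives $0\ge c_0-O(k^{-1/2})-o(1)$. Thus $k$ is bounded. The height is bounded by Lemma~\ref{bounded}, and Northcott's theorem applies.
\end{proof}

\section{Roots shared by infinitely many degrees}

In this section we examine the finite set left by Theorem~\ref{degree}.

\begin{theorem}[Recurring roots]\label{fixed}
If $y_n(\xi)=0$ for infinitely many $n$, then $\xi=\sin^2\varphi$ with $\varphi\in\pi\Q$ and $0<\varphi<\pi/2$.
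\end{theorem}

Fix such a $\xi$; constants may now depend on it. Its conjugates lie in $(0,1)$ by Lemma~\ref{complex}. Let $t$ be one of them, and let $p\nmid d$ be a prime so large that it is unramified in $\Q(\xi)$ and that $t,1-t$ are units. Write
\[
n+\alpha=A_0+pA_1,\qquad n+\beta=B_0+pB_1,
\]
with integers $0\le A_0,B_0<p$ and with $A_1,B_1\in d^{-1}\Z$. Put $K_i=(1+(1-t)X)^{A_i}(1-tX)^{B_i}$ and $K_1=\sum\mu_iX^i$. Modulo the maximal ideal,
\begin{equation}\label{frob}
K=K_0K_1^p\equiv K_0\sum_i\mu_i^pX^{pi}.
\end{equation}
Only the indices with $n-1-A_0-B_0\le pi\le n$ affect $\kappa_{n-1}$ and $\kappa_n$. They form the set
\[
I=\Bigl\{i\ge0:\ A_1+B_1-\frac{n+\alpha+\beta+1}p\le i\le\frac np\Bigr\}.
\]

\begin{lemma}\label{modp}
We have $V_n(t)\equiv(0,0)$ if and only if $\mu_i\equiv0$ for all $i\in I$.
\end{lemma}

\begin{proof}
Sufficiency follows from \eqref{frob}. Conversely, let $V_n(t)\equiv(0,0)$. Then $ST'\equiv LT$ by \eqref{trunc}, and $SK_0'\equiv LK_0$. So the reduction of $T/K_0$ has derivative zero and is a rational function of $X^p$. Its finite poles have order less than $p$, so it is a polynomial, of degree at most $n-2-A_0-B_0$. It agrees with $\sum\mu_i^pX^{pi}$ modulo $X^{n+1}$, which proves the claim.
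\end{proof}

\begin{lemma}\label{smallheight}
As $n\to\infty$ through all integers, $h(V_n(\xi))=o(n)$.
\end{lemma}

\begin{proof}
We first show that $\Delta(n,\xi)/n$ converges. Fix $\epsilon>0$ and consider $\epsilon n<p\le3dn$. If $pp^*\equiv1\pmod d$, then $A_1$ is the largest element of $p^*\alpha+\Z$ not exceeding $(n+\alpha)/p$, and similarly for $B_1$. Discard the $O_\epsilon(1)$ primes for which $n/p$ is within $(|\alpha|+|\beta|+1)/p$ of $d^{-1}\Z$. For the others, $(A_1,B_1,I)$ depends only on the pair $(p\bmod d,\lfloor dn/p\rfloor)$.

Thus only finitely many algebraic numbers $\mu_i$, $i\in I$, occur as $n$ and $p$ vary. For large $n$, each is zero or a unit at every place above $p$. Moreover $\Delta_p\in\{0,\log p\}$, by Theorem~\ref{local} and because $p$ is unramified. By Lemma~\ref{modp}, the same pair determines which value is taken. The prime number theorem in progressions now shows that $n^{-1}\sum_{p>\epsilon n}\langle\Delta_p(n,\xi)\rangle$ converges. The smaller primes contribute $O(\epsilon)+o(1)$ by \eqref{lambda}, so $\Delta(n,\xi)/n$ converges.

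By Lemma~\ref{bounded}, applied to the degrees with $y_n(\xi)=0$, the limit is $H(\xi)$. The assertion follows from \eqref{hV} and Lemma~\ref{complex}.
\end{proof}

\begin{lemma}[Congruences in the degree]\label{period}
There are $c>0$, $q\in\{1,2\}$ and, for large $n$, sets $\mathcal P_n$ of primes $p>n/3$ with $\sum_{p\in\mathcal P_n}\log p\ge cn$, having the following property. For $p\in\mathcal P_n$ we have $n-qp\ge cn$, and the points $V_n(\xi)$ and $V_{n-qp}(\xi)$ of $\mathbb P^1$ have the same reduction at every place above $p$.
\end{lemma}

\begin{proof}
Let $a\le b$ be the fractional parts of $\alpha,\beta$, in some order. The inequality
\begin{equation}\label{cell}
0<\{\nu-\alpha\}+\{\nu-\beta\}-\nu<1
\end{equation}
holds on $(a,b)$ if $a<b$, on $(2a,1)$ if $a=b<\frac12$, and on $(0,2a-1)$ if $a=b>\frac12$. Choose a closed subinterval $J$ of positive length disjoint from $d^{-1}\Z$. On $J$, the numbers $\alpha'=\nu-\{\nu-\alpha\}$ and $\beta'=\nu-\{\nu-\beta\}$ are constant and exceed $-1$. We can therefore choose $q\in\{1,2\}$ with $P_q^{(\alpha',\beta')}(1-2\xi)\ne0$.

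Let $\mathcal P_n$ consist of the primes $p\equiv1\pmod d$ with $n/p-q\in J$. The size conditions hold for a suitable $c$. For these primes $A_1=q+\alpha'$ and $B_1=q+\beta'$, and \eqref{cell} gives $I=\{q\}$. Also $\mu_q=P_q^{(\alpha',\beta')}(1-2t)$ is a unit, so $V_n(t)\not\equiv(0,0)$ by Lemma~\ref{modp}. The degrees $n$ and $n-qp<p$ have the same $K_0$, so \eqref{frob} gives $V_n(t)\equiv\mu_q^pV_{n-qp}(t)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{fixed}}]
Let $k=[\Q(\xi):\Q]$. By the finiteness of the class group and the unit theorem, the point $V_n(\xi)$ has integral coordinates $(a_n,b_n)$ in $\Q(\xi)$ that generate one of finitely many ideals and have all conjugates $\ll\exp h(V_n(\xi))=\ee^{o(n)}$.

Choose $0<\epsilon<1/3$ with $3\epsilon\log(\ee/\epsilon)<c$, put $l=\lceil2k/\epsilon\rceil$, and let $N$ be large. Consider
\[
W_n=\sum_{0\le i\le\epsilon N}\binom niR_i(a_n,b_n),
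\]
where the $R_i$ are binary forms of degree $l$ with integer coefficients. The conditions $W_n=0$ for $cN\le n\le N$ amount to at most $kN$ linear equations over $\Z$ in at least $2kN$ unknowns. By Siegel's lemma there is a nonzero solution with coefficients at most $(\ee/\epsilon)^{\epsilon N}\ee^{o(N)}$. For $n\ge N$, every conjugate of $W_n$ then has absolute value at most $(\ee/\epsilon)^{2\epsilon n}\ee^{o(n)}<\ee^{cn}$.

We claim that $W_n=0$ for all $n\ge cN$. Let $n>N$, and assume this for smaller indices. For $p\in\mathcal P_n$ we have $p>\epsilon N$, so $\binom ni\equiv\binom{n-qp}i\pmod p$. By Lemma~\ref{period}, $W_n$ is congruent to a multiple of $W_{n-qp}=0$ at every place above $p$. As $p$ is unramified, $p\mid W_n$. So $W_n$ is divisible by a rational integer at least $\ee^{cn}$, and must vanish.

Let $R_i$ be the nonzero form of largest index. Dividing $W_n=0$ by $\binom ni$ shows that every limit point of $V_n(\xi)$ in $\mathbb P^1(\mathbb R)$ is a zero of $R_i$. Write $\xi=\sin^2\varphi$ with $0<\varphi<\pi/2$. By \eqref{der} and the leading term in Theorem~\ref{hahn},
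\[
V_n(\xi)=\bigl[\sin\psi_n+o(1):\ \sin\varphi\cos\varphi\cos\psi_n+o(1)\bigr].
\]
There are only finitely many limit points, so $\varphi/\pi$ is rational.
\end{proof}

\section{Two bounds for the discriminant in the half-integer case}

In this section $\alpha$ and $\beta$ are half-integers, so $M$ is an integer. Put $a=|\alpha|-\frac12$ and $b=|\beta|-\frac12$. By symmetry we assume $a\ge b$, so that $a\ge1$.

\begin{theorem}[Half-integer parameters]\label{half}
If $(z+z^{-1})/2$ is a root of $P_n^{(\alpha,\beta)}$ of degree at most $n/2$, then $z$ is a root of unity of degree at most $2a$.
\end{theorem}

\subsection{An equation for the roots}

Put $z=\ee^{2\ii\varphi}$ and $w=(z+1)/(z-1)$. The two numerators in \eqref{normal} are $a(a+1)$ and $b(b+1)$. We use the classical Darboux operator $\partial_\varphi-j\cot\varphi+l\tan\varphi$. Direct differentiation shows that it takes solutions of the equation with $(a,b)=(j-1,l-1)$ to solutions with $(a,b)=(j,l)$, and multiplies Wronskians by $M^2-(j+l)^2$. Apply it to $\ee^{\pm\ii M\varphi}$ for $j=1,\ldots,a$, with $l=l_j=\max(0,j-a+b)$. Up to the factors $(\pm\ii)^a$ we obtain the solutions
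\[
u_+=\ee^{\ii M\varphi}\chi,\qquad u_-=\ee^{-\ii M\varphi}\tilde\chi,\qquad\tilde\chi(M,z)=\chi(M,1/z),
\]
of \eqref{normal}, where $\chi=\chi_a$ is defined by
\begin{equation}\label{chi}
\chi_0=1,\qquad\chi_j=(M+2z\partial_z-jw-l_j/w)\chi_{j-1}.
\end{equation}
Thus $\chi$ is monic of degree $a$ in $M$. The functions $Q=(z^2-1)^a\chi$ and $\tilde Q=(z^2-1)^a\tilde\chi$ lie in $\Z[M,z]$ and have degree at most $2a$ in $z$. For every value of $M$, the function $\chi$ has a pole of order exactly $a$ at $z=1$, since step $j$ multiplies the leading Laurent coefficient by $2-4j$.

Let $\mathcal M$ consist of the $2a+1$ distinct integers $0$ and $\pm(j+l_j)$, and put $\Pi(M)=\prod_{m\in\mathcal M}(M-m)$. The Wronskian of $u_-,u_+$ is $2\ii\Pi(M)$. Equivalently, identically in $M$ and $z$,
\begin{equation}\label{wronsk}
M+z\partial_z\log(\chi/\tilde\chi)=\Pi(M)/(\chi\tilde\chi).
\end{equation}
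The function $u$ in \eqref{normal} is even or odd in $\varphi$, and $u_-(\varphi)=u_+(-\varphi)$. So $u$ is a multiple of $u_++u_-$ or of $u_+-u_-$, respectively. For a root $(z+z^{-1})/2$ of $P_n^{(\alpha,\beta)}$ we have $z\ne\pm1$ and
\begin{equation}\label{rooteq}
z^M\chi=\pm\tilde\chi\ne0.
\end{equation}
Here the two sides are nonzero because the Wronskian is nonzero.

\begin{lemma}\label{halfheight}
Let $z\ne0,\pm1$ satisfy \eqref{rooteq} and have degree $\ell\le n$. Then $h(z)\le(a+o(1))\frac{\log n}{2n}$. Moreover, either $z$ is a root of unity with $\ell\le2a$, or $\ell\gg n/\log n$.
\end{lemma}

\begin{proof}
We have $Mh(z)=h([Q:\tilde Q])\le a\log M+2ah(z)+O(1)$, which gives the height bound. If $z$ is not an algebraic integer, then $\ell h(z)\ge\log2$, and so $\ell\gg n/\log n$.

Suppose that $z$ is an algebraic integer. Uniformly on $\mathbb C\setminus\{\pm1\}$,
\begin{equation}\label{near}
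M^{-a}\chi,\ M^{-a}\tilde\chi=1+O\bigl(M^{-1}\max(1,|z^2-1|^{-a})\bigr).
\end{equation}
Hence every solution of \eqref{rooteq} has $|z|\le1+M^{-1/(2a)}$. The rational function $z^M\chi/\tilde\chi$ has degree at most $M+2a$, and maps the unit circle to itself with winding number at least $M-2a$. So at most $8a$ solutions lie off the circle. It follows that $\ell h(z)\ll M^{-1/(2a)}$, and $z$ is a root of unity by Theorem~\ref{heights}.

Now $\nu=\tilde\chi/\chi=\pm z^M$ is also a root of unity. By \eqref{near}, $|(\nu-1)(z^2-1)^a|\ll1/M$ at every conjugate. This algebraic integer is therefore zero, so $z$ is a root of $Q-\tilde Q$. That polynomial is nonzero, since otherwise \eqref{wronsk} would make $\chi$ constant. Thus $\ell\le2a$.
\end{proof}

\subsection{A local lower bound}

For algebraic $z$, let $\rho_p(z)=\sum_{z'}\delta_p(z,z')/\log p$, where $z'$ runs over the other conjugates of $z$ over $\Q$. If $g$ is its primitive minimal polynomial, then $v_p(\disc g)=\sum_{g(z)=0}\rho_p(z)$. The solutions of \eqref{rooteq} are roots of
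\[
f(Z)=Z^{2M}Q(M,Z)^2-\tilde Q(M,Z)^2.
\]

\begin{lemma}[Levels]\label{levels}
There is a constant $C$ with the following property. Let $m\in\mathcal M$, let $N=2(M-m)$, and let $p$ be a prime with $e=v_p(N)\ge1$. Each root $z$ of $f$ can be given a level $j(z)\in\{0,\ldots,e\}$ so that:
\begin{enumerate}
\item at most $Cnp^{j-e}$ roots have level $j$;
\item $\rho_p(z)\ge j(z)-C/p$;
\item if $p>C$, at most $C$ roots have level $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $M=m$, the function $z^m\chi/\tilde\chi$ is constant by \eqref{wronsk}. It is inverted by $z\mapsto1/z$, so it equals $\pm1$. Hence
\[
U(Z):=\tilde Q(m,Z)^2=Z^{2m}Q(m,Z)^2,\qquad f\equiv(Z^N-1)U\pmod{M-m}.
\]
Let $f_0,U_0$ be the quotients of $f,U$ by the content of $U$, and let $\gamma$ be the valuation of twice that content. Then
\begin{equation}\label{f0}
f_0\equiv(Z^N-1)U_0\pmod{p^{e-\gamma}}.
\end{equation}
Put $q_j=p^{j-1}(p-1)$. Let $j_0$ be the least positive integer such that
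\[
q_{j_0+1}>4a,\qquad(4a+p^{j_0})/q_{j_0+1}<j_0-\gamma.
\]
Both $\gamma$ and $j_0$ are bounded, and $\gamma=0$, $j_0=1$ for large $p$. If $e<j_0$, then $p^e$ is bounded, and we give every root level $0$. Assume now that $e\ge j_0$.

Let $\zeta$ be one of the $N/p^e$ roots of unity with $\zeta^{N/p^e}=1$, and let $c\le4a$ be the multiplicity of its reduction as a root of $U_0$. By \eqref{f0}, exactly $c+p^e$ roots of $f$ are congruent to $\zeta$. Only $O(1)$ roots lie outside these classes; they receive level $0$.

Substitute $Z=\zeta(1+Y)$. The $c$ roots of $U_0$ with $v_p(Y)>0$ have $v_p(Y)\ge1/(4a)$. The roots of $(1+Y)^N-1$ with $v_p(Y)>0$ are $0$ and, for each $1\le j\le e$, exactly $q_j$ roots of valuation $1/q_j$. So the descending part of the Newton polygon of $(Z^N-1)U_0$ ends with the vertices
\[
(c+p^j,\ e-j),\qquad j_0\le j\le e.
\]
By the choice of $j_0$, the lines through these edges meet the vertical axis below height $e-\gamma$. Hence $f_0$ has the same vertices. For $j_0<j\le e$, Theorem~\ref{newton} gives $q_j$ conjugate roots with $v_p(z-\zeta)=1/q_j$, and we give them level $j$.

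For such a root, $v_p(U_0(z))=c/q_j$, so \eqref{f0} gives $v_p(z^N-1)\ge e-\gamma-c/q_j$. Differentiating \eqref{f0} gives the same lower bound for $v_p(f_0'(z))$. The latter is the sum of $v_p(z-z')$ over the other roots $z'$ in the class of $\zeta$. Each higher level contributes $1$ to this sum, and each of the $c+p^{j-1}$ roots closer to $\zeta$ contributes $1/q_j$. The remaining $z'$ are conjugate to $z$. Therefore
\[
\rho_p(z)\ge j-\gamma-(2c+p^{j-1})/q_j\ge j-C/p.
\]
There remain $c+p^{j_0}$ roots in each class. For bounded $p$ we give them level $0$, and the lemma follows.

Let $p$ be large. The coefficient of $Y^i$ in $f$ has valuation at least $e$ for $i<c+p$, and valuation $e-1$ for $i=c+p$. Put $\Psi=\partial_M\log(\chi/\tilde\chi)|_{M=m}$; then $U\Psi$ is a Laurent polynomial independent of $n$. Expanding $f=(Z^N-1)Z^{2m}Q^2+(Z^{2m}Q^2-\tilde Q^2)$ to first order in $N$ gives
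\[
f/N\equiv U\cdot\bigl(\log(1+Y)+\Psi\bigr)\pmod{p,\,Y^p},
\]
where the logarithm is truncated below degree $p$. Differentiating \eqref{wronsk} in $M$ gives
\[
1+Z\Psi'(Z)=\Pi'(m)/(\chi\tilde\chi)(m,Z).
\]
The right side is nonzero and vanishes at $Z=1$. So $\Psi$ and $1/Z+\Psi'$ are nonzero rational functions, and they stay nonzero modulo large $p$.

Let $i_\zeta$ be the least index of a coefficient of $f$ with valuation exactly $e$. Modulo $Y^{p-1}$, the derivative of $\log(1+Y)+\Psi$ is $\zeta(1/Z+\Psi')$, whose reduction vanishes to bounded order. Hence $i_\zeta=O(1)$. Moreover $i_\zeta=0$ outside the $O(1)$ classes in which $U\Psi$ reduces to zero. The polygon thus has an edge from $(i_\zeta,e)$ to $(c+p,e-1)$. Its $q=c+p-i_\zeta$ roots are conjugate and have $\rho_p\ge(q-1)/q$. We give them level $1$, and give level $0$ to the $\sum i_\zeta=O(1)$ roots left over.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{half}}]
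Let $g$ be the primitive minimal polynomial of $z$, of degree $\ell\le n$. By Lemma~\ref{halfheight}, it suffices to rule out $\ell\gg n/\log n$. That lemma and Theorem~\ref{heights} give
\begin{equation}\label{upper}
\ell^{-1}\log|\disc g|\le(1+a\ell/n+o(1))\log n.
\end{equation}

For each $p\mid\Pi(M)$, choose $m$ so that $e_p=v_p(2(M-m))$ is maximal, and put $\Omega=\prod p^{e_p}$. The numbers $M-m$ have bounded pairwise greatest common divisors, so $\log\Omega=(2a+1)\log n+O(1)$. Lemma~\ref{levels}(1) gives $\langle p^{e_p-j(z)}\rangle\le C(e_p+1)n/\ell$. By concavity,
\[
\langle e_p-j(z)\rangle\log p\le\log(n/\ell)+\log(C(e_p+1)).
\]
If $e_p=1$, the left side is $O(1)$ by Lemma~\ref{levels}(3). Let $\omega_2$ be the number of primes with $e_p\ge2$. Summing Lemma~\ref{levels}(2) over $p$, we obtain
\[
\ell^{-1}\log|\disc g|\ge\log\Omega-\omega_2\log(n/\ell)-O(\log\tau(\Omega)).
\]
Comparison with \eqref{upper} yields
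\begin{equation}\label{compare}
a(2-\ell/n)\log n\le\omega_2\log(n/\ell)+o(\log n).
\end{equation}
The primes counted by $\omega_2$ have product at most $\Omega^{1/2}$, so $\omega_2\le(a+\frac12+o(1))\log n/\log\log n$.

If $\ell\ge n/4$, the right side of \eqref{compare} is $o(\log n)$, while the left side is at least $\log n$. If $\ell<n/4$, we use $\log(n/\ell)\le\log\log n+O(1)$ and find $7a/4\le a+\frac12+o(1)$. This is also impossible, since $a\ge1$.
\end{proof}

\section{The exceptional factors and proof of the main theorem}

We return to general $\alpha,\beta$ as in Theorem~\ref{main}. It remains to decide which cosines of rational multiples of $\pi$ are roots.

\begin{lemma}\label{cos}
Fix $\varphi\in\pi\Q$ with $0<\varphi<\pi/2$. For large $n$, we have $P_n^{(\alpha,\beta)}(\cos2\varphi)=0$ if and only if $E_n(\cos2\varphi)=0$.
\end{lemma}

\begin{proof}
For $\alpha=\beta$ and odd $n$, parity gives the root $0$. For $(\alpha,\beta)=(\frac52,\pm\frac32)$, formula \eqref{chi} gives $\chi=M^2-(3w+1/w)M+3w^2$, and $u$ is a multiple of $u_+-u_-$. At $\varphi=\pi/3$ we have $w^2=-1/3$, so $u_+-u_-=2\ii(M^2-1)\sin(M\pi/3)$. Since $M$ is $2n+5$ or $2n+2$, this vanishes for $n\equiv2\pmod3$. By symmetry, the root of $E_n$ is a root of $P_n^{(\alpha,\beta)}$ in every case.

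Suppose that the converse fails for infinitely many $n$. We may assume that $\ee^{\ii\psi_n}$ is the same for all of them. Theorem~\ref{hahn} gives $\re(\ee^{\ii\psi_n}s_m)=0$ for every $m$. As $s_0=1$, we have $\cos\psi_n=0$, and all $s_m$ are real. So $\log\sum s_mw^m$ has real coefficients. Put $\lambda=\frac14-\alpha^2$, $\mu=\frac14-\beta^2$ and $\sigma=\tan^2\varphi$. We have
\[
\log F_\alpha(w)=\lambda w+\lambda w^2+\tfrac13\lambda(\lambda+6)w^3+\cdots,
\]
and likewise for $F_\beta$. The imaginary part of the coefficient of $w$ gives $\lambda=\mu\sigma$. The Chebyshev pairs are excluded, so $\lambda\mu\ne0$ and $\sigma$ is rational. Then $\cos2\varphi$ is rational, which forces $\sigma\in\{\frac13,1,3\}$. The imaginary part of the coefficient of $w^3$ gives
\[
(\lambda+6)(1-3\sigma)+(\mu+6)\sigma(3-\sigma)=0.
\]

If $\sigma=1$, then $\alpha=\pm\beta$ and $\psi_n=n\pi/2+(\beta-\alpha)\pi/4$. Thus $\beta-\alpha\in2\Z$. Since neither parameter is a negative integer, $\alpha=\beta$, and $n$ is odd.

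If $\sigma=\frac13$, then $\cos2\varphi=\frac12$, $\mu=-6$ and $\lambda=-2$. So $|\alpha|=\frac32$ and $|\beta|=\frac52$. The condition $\cos\psi_n=0$ reads $4n\equiv1-2\beta\pmod{12}$, which gives $\beta=\frac52$ and $n\equiv2\pmod3$. The case $\sigma=3$ is symmetric. In each case $E_n(\cos2\varphi)=0$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of the main theorem (Theorem \ref{main})}]
By Lemma~\ref{cos}, the quotient is a polynomial. Suppose that it is reducible for infinitely many $n$. For each of them it has a root $x_n$ of degree at most $n/2$. Since the roots of $P_n^{(\alpha,\beta)}$ are simple, $E_n(x_n)\ne0$. By Theorem~\ref{degree} or Theorem~\ref{half}, one value of $x_n$ occurs infinitely often. By Theorem~\ref{fixed} or Theorem~\ref{half}, it is $\cos2\varphi$ with $\varphi\in\pi\Q$ and $0<\varphi<\pi/2$. This contradicts Lemma~\ref{cos}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{galois}}]
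The hypothesis excludes equal parameters and pairs of half-integers. Hence $E_n=1$, and the factor with symmetric Galois group given by \cite[Theorem~1.6]{ND} is the whole polynomial.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{gutkin}}]
Write $M=2n+2+\varepsilon$ with $\varepsilon\in\{0,1\}$, and take $(\alpha,\beta)=(\frac32,\varepsilon-\frac12)$. Then $\chi=M-w$, and the given polynomial is $(z-1)(z^M\chi+\tilde\chi)$. Since $u$ is even, this is a constant multiple of
\[
(z-1)^3(z+1)^\varepsilon\cdot z^nP_n^{(\alpha,\beta)}\bigl((z+z^{-1})/2\bigr).
\]
A root $x$ of $P_n^{(\alpha,\beta)}$ has degree $n$ by Theorem~\ref{main}, and lies in $(-1,1)$. The corresponding $z$ is not real, so it has degree $2n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.
\bibitem{Borisov} A. Borisov, On some polynomials allegedly related to the $abc$ conjecture, \emph{Acta Arith.} \textbf{84} (1998), 109--128.
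\bibitem{BFLT} A. Borisov, M. Filaseta, T. Y. Lam and O. Trifonov, Classes of polynomials having only one non-cyclotomic irreducible factor, \emph{Acta Arith.} \textbf{90} (1999), 121--153.
\bibitem{Deng} Z. Deng, A proof of the irreducibility conjecture for Legendre polynomials, arXiv:2609.22336.
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.
\bibitem{Dob} E. Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, \emph{Acta Arith.} \textbf{34} (1979), 391--401.
\bibitem{DGS} B. Dwork, G. Gerotto and F. J. Sullivan, \emph{An Introduction to $G$-Functions}, Princeton University Press, 1994.
\bibitem{FRL} C. Favre and J. Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \emph{Math. Ann.} \textbf{335} (2006), 311--361.
\bibitem{Hahn} E. Hahn, Asymptotik bei Jacobi-Polynomen und Jacobi-Funktionen, \emph{Math. Z.} \textbf{171} (1980), 201--226.
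\bibitem{KM} B. Kadets and D. Mangoubi, Root sharing and $2$-adic interpolation for Legendre polynomials, arXiv:2611.09312.
\bibitem{Mahler} K. Mahler, An inequality for the discriminant of a polynomial, \emph{Michigan Math. J.} \textbf{11} (1964), 257--262.
\bibitem{ND} K.-H. Nguyen-Dang, Arithmetic of Jacobi polynomials, arXiv:2611.35364.
\bibitem{PZ} A. Perelli and U. Zannier, On recurrent mod $p$ sequences, \emph{J. Reine Angew. Math.} \textbf{348} (1984), 135--146.
\bibitem{Szego} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.
\bibitem{Wahab} J. H. Wahab, New cases of irreducibility for Legendre polynomials, \emph{Duke Math. J.} \textbf{19} (1952), 165--176.
\end{thebibliography}
\end{document}
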